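# Cyclic traces and the framed bordism classes of exact Lagrangian spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** Porcelli and Smith proved that quasi-isomorphic framed Lagrangian homology spheres are framed bordant modulo multiples of the Hopf map $\eta$. We show that the difference lies in the image of $J$, and that it vanishes unless the dimension is $0$, $1$ or $3$ mod $8$. We also prove that every closed exact Lagrangian in the cotangent bundle of a homotopy sphere of even dimension $n\ge 6$ is diffeomorphic to the zero section.

## 1. Introduction

Let $X^{2n}$ be a connected Liouville manifold with a stable complex trivialisation of $TX$. A *brane* is a closed exact Lagrangian $L$ with a nullhomotopy of its stable Gauss map. The nullhomotopy determines a grading and a stable framing, and every shift of the grading arises from some nullhomotopy. So a brane gives an object of the Fukaya category $\mathcal F(X;\mathbb Z)$ and a class $[L]\in\Omega_n^{fr}(X)$. Write $\pi_k$ for the $k$-th stable stem and $\pi^*$ for stable cohomotopy.

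### Previous results

* Porcelli and Smith [PS1] proved that if $n\ge4$ and the branes $L,K$ are quasi-isomorphic homology spheres, then $[K]-[L]\in\Omega^{fr}_1(X)\cdot\pi_{n-1}$.
* They later showed [PS2, PS3] that for arbitrary quasi-isomorphic branes, $K$ is isomorphic over the sphere spectrum to $L$ with some spherical local system $\xi$, and that $[K]=[L]\cap[\eta\xi]$. See also [ADP]. For homology spheres this still allows any element of $\eta\pi_{n-1}$ as the difference.
* For a closed exact $L\subset T^*\Sigma$, with $\Sigma$ a homotopy sphere, $[L]-[\Sigma]$ is a multiple of $\eta$ in $\pi_n/\operatorname{im}J$ [AACK, AG, PS1]. For odd $n$, an exact Lagrangian in $T^*S^n$ bounds a parallelizable manifold [Ab1, ES, EKS]. The 2026 note [AG] lists $T^*S^{10}$ as the first open case.

The multiples of $\eta$ are nonzero modulo $\operatorname{im}J$ in infinitely many dimensions, including every $n=8j+2$.

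### New results

**Theorem A.** *Let $n\ge4$, and let $L,K\subset X$ be branes which are integral homology spheres and are quasi-isomorphic in $\mathcal F(X;\mathbb Z)$. Then*
$$[K]-[L]=\beta\cdot[\mathrm{pt}]\ \text{ in }\Omega_n^{fr}(X),\qquad\text{for some }\beta\in\operatorname{im}J\cap\eta\pi_{n-1}.$$
*In particular, $[K]=[L]$ in $\pi_n/\operatorname{im}J$ for all $n\ge4$, and $[K]=[L]$ in $\Omega^{fr}_n(X)$ if $n\equiv2,4,5,6,7\pmod 8$.*

For $n\equiv0,1\pmod8$ the remaining ambiguity is unavoidable. There $\pi_{n+1}(U/O)\to\pi_nO$ is onto, so changing the nullhomotopy changes $[L]$ by any element of $\operatorname{im}J$ without changing the object of $\mathcal F(X;\mathbb Z)$. Thus Theorem A is optimal unless $n\equiv3\pmod 8$. In that case I do not know whether the element of order two in $\operatorname{im}J$ occurs.

**Corollary B.** *Let $n\ge5$.*

1. *If $L,K$ in Theorem A are homotopy spheres, they differ by an element of $bP_{n+1}$. If $n$ is even, they are diffeomorphic.*
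2. *If $\Sigma$ is a homotopy $n$-sphere, every closed exact Lagrangian in $T^*\Sigma$ differs from $\Sigma$ by an element of $bP_{n+1}$. If $n$ is even, it is diffeomorphic to $\Sigma$. Hence, for even $n$, homotopy $n$-spheres have symplectomorphic cotangent bundles if and only if they are diffeomorphic.*

Part 1 follows from Theorem A because the kernel of $\Theta_n\to\pi_n/\operatorname{im}J$ is $bP_{n+1}$, which vanishes for even $n$ [KM].

The new point is a constraint on the local system $\xi$. Let $\gamma$ generate the cyclic group $C_m$. A stable spherical fibration $\xi$ over $Y$ gives a fibration $\xi^{\wedge m}$ over $Y\times BC_m$, of which $\gamma$ is an automorphism. Its fibrewise trace is a class
$$\tau_m(\xi)=\operatorname{tr}(\gamma\mid\xi^{\wedge m})\in\pi^0(Y\times BC_m).$$
Call $\xi$ *cyclically constant* if $\tau_m(\xi)$ is the pullback of $\tau_1(\xi)$ for every power $m$ of $2$. For $\alpha\in\pi_k$, let $\xi_\alpha$ be the fibration over $S^{k+1}$ with clutching function $1+\alpha$.

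**Theorem C.** *If $k\ge3$ and $\xi_\alpha$ is cyclically constant, then $\eta\alpha\in\operatorname{im}J$.*

Sections 2 and 3 prove Theorem C. Section 4 proves Corollary B(2) using generating functions, independently of Floer homotopy theory. Section 5 proves Theorem A. Like [PS1], it relies on the gluing theorems of [FOOO, La], which are stated in §5.1. We apply them to families of discs of arbitrary dimension, whereas [PS1] needs only one-parameter families.

The classes $\tau_m$ are modelled on the cyclotomic trace [BHM]. The identity $\tau_1(\xi_\alpha)=1+\eta\alpha$ goes back to [BW]. In low degrees, information related to Theorem C is contained in Rognes's computation of the Hatcher–Waldhausen map [Ro]. The operations of §3 are in the style of Segal [Se]. Section 5 borrows boundary paths from [BC] and the idea of rotating discs from the cyclic open-closed map [Ga].

## 2. Cyclic traces

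Let $\rho=\mathbb R\oplus\bar\rho$ be the regular representation of $C_m$. An automorphism $f$ of a stable spherical fibration $\zeta$ over $Z$ is multiplication by a unit $[f]\in\pi^0(Z)$. As for any invertible object of a symmetric monoidal category,
$$\operatorname{tr}f=[f]\cdot[\text{symmetry of }\zeta\wedge\zeta].\tag{1}$$

**Lemma 2.1.** *For a vector bundle $W$, we have $\tau_m(S^W)=\tau_1(S^W)$.*

*Proof.* We have $(S^W)^{\wedge m}=S^W\wedge S^U$ with $U=W\otimes\bar\rho$, so it suffices to show $\operatorname{tr}(\gamma\mid S^U)=1$. The symmetry of $U\oplus U$ is conjugate to $1\oplus(-1)$. By (1) the trace is therefore $[-\gamma|_U]$. Since $-\gamma$ has no negative eigenvalue on $\bar\rho$, the linear path from it to the identity consists of equivariant isomorphisms. ∎

As $\tau_m$ is multiplicative, a suspension of $\xi$ multiplies every $\tau_m(\xi)$ by $-1$. Write
$$\tau_m(\xi_\alpha)=1+t_m(\alpha),\qquad t_m(\alpha)\in\pi^{-k-1}(BC_m).$$

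Let $\mu:S^1\times BC_m\to BC_m$ be induced by $(j,g)\mapsto\gamma^jg$. Let $\ell=(1,\eta):S^1\to S^1\vee S^0\simeq S^1_+$ be the stable map given by the Lie-framed circle. In any cohomology theory put $d=\ell^*\mu^*$. This operator lowers degree by one, and commutes with inflation along $C_m\to C_m/C_2=C_{m/2}$. Let $P_m(g)=g^{\wedge m}$ be the power operation $\pi^0(Y)\to\pi^0(Y\times BC_m)$.

**Lemma 2.2.** *For $k\ge3$, we have $t_m(\alpha)=\pm\, d\big(P_m(1+\alpha)-1\big)$, with sign independent of $m$. In particular $t_1(\alpha)=\eta\alpha$.*

*Proof.* Let $\mathfrak p$ be the Picard spectrum of $\mathbb S$. Then $\mathfrak p^0(Z)$ is the group of stable spherical fibrations over $Z$, and $\mathfrak p^{-1}(Z)=\pi^0(Z)^\times$. A pair $(\zeta,f)$ over $Z$ is a class in $\mathfrak p^0(S^1\times Z)$ with components $[f]$ and $\zeta$. Multiplication by $\eta$ sends $\zeta$ to its symmetry. So (1) says that $\operatorname{tr}f=\ell^*(\zeta,f)$.

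The monodromy of $\mu^*\xi^{\wedge m}$ around $S^1$ is $\gamma$. Hence $\tau_m(\xi)=d(\xi^{\wedge m})$ in $\mathfrak p$-cohomology. The clutching function of $\xi_\alpha^{\wedge m}$ is
$$P_m(1+\alpha):S^k\wedge BC_{m+}\to Q_1S^0,$$
so up to sign $\tau_m(\xi_\alpha)$ is $d$ of this map.

Since $k\ge3$, the map $S^k\wedge\ell$ is realised by a map of spaces. So $d$ is here precomposition with a map of spaces, and commutes with the translation $Q_1S^0\simeq Q_0S^0$. ∎

## 3. Proof of Theorem C

Since $2\eta\alpha=0$, we localise at $2$ throughout this section. Let $m=2^i\ge2$.

### 3.1 Known results used

**(H1)** There is a cofibre sequence $\Sigma^\infty_+BC_m\to\mathbb S^{C_m}\to\mathbb S^{C_m/C_2}$. The second map takes $C_2$-fixed points and is split by inflation. For a finite $2$-group $G$, the map $\mathbb S^G\to\mathbb S^{hG}$ is a $2$-adic equivalence [Ca]. In particular the norm $\Sigma^\infty_+BC_m\to\mathbb S^{hC_m}$ is injective on homotopy groups. Also $[BG,Q_0S^0]=I(G)\otimes\mathbb Z_2$, where $I(G)$ is the augmentation ideal of the Burnside ring $A(G)$.

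**(H2)** Let $u:\mathbb S\to R=L_{K(1)}\mathbb S$ be the unit. Then $R$ is the fibre of $\psi^3-1$ on $2$-complete $KO$ [Bo]. Write $h:R\to KO$ and $\partial:\pi_{j+1}KO\to\pi_jR$ for the resulting maps.

* For $j\ge3$, $u$ maps $\operatorname{im}J\subset\pi_j$ isomorphically onto $\ker h\subset\pi_jR$.
* In positive degrees, $h$ vanishes except in degrees $1,2$ mod $8$.
* We have $\pi_{8j+1}R=(\mathbb Z/2)^2$ and $\pi_{8j+6}R=0$.
* We have $\pi_0R=\mathbb Z_2[\varepsilon]/(2\varepsilon,\varepsilon^2)$, with $\varepsilon=\partial\eta$.

**(H3)** There is a splitting $Q_0S^0\simeq\mathcal J\times\mathcal C$, where $\mathcal J=\operatorname{fib}(\psi^3-1:BO\to BSpin)$ and $\mathcal C$ is the fibre of the unit $Q_0S^0\to\mathcal J$ [Ma, Chapters V and VIII]. The space $\mathcal C$ is simply connected, and its homotopy groups are finite $2$-groups. Since $\mathcal J$ is a covering space of $\Omega^\infty_0R$, we get $[Y,\mathcal C]=\ker u\subset[Y,Q_0S^0]$ for connected $Y$.

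The mod $2$ cohomology of symmetric groups is detected on elementary abelian $2$-groups [MM, Chapter 3]. The same therefore holds for $Q_0S^0$ and for its retract $\mathcal C$.

**(H4)** For finite $G$, the norm $L_{K(1)}(R_{hG})\to R^{hG}$ is an equivalence, and $R^{tG}$ is rational [HS]. Inverting the norm and collapsing $BG$ gives an $R$-linear map $\int_G:R^{hG}\to R$. It satisfies $\int_G[G/H]=|BH|:=\int_H1$, and $|BH|$ is multiplicative in products of groups. Carmeli and Yuan [CY] proved that
$$|BC_2|=1+\varepsilon.$$

### 3.2 An operation detected by cyclic traces

Taking smash powers of self-maps of spheres defines a based map
$$w_m:Q_0S^0\to\Omega^\infty\mathbb S^{C_m},\qquad w_m(y)=(1+y)^{\wedge m}-\operatorname{inf}(1+y)^{\wedge m/2}.$$
The $C_2$-fixed part of $g^{\wedge m}$ is $g^{\wedge m/2}$. So by (H1), $w_m$ lifts uniquely to $z_m:Q_0S^0\to Q(BC_{m+})$. Collapsing $BC_m$ gives a based map
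$$\Phi_m:Q_0S^0\to Q_0S^0.$$

**Lemma 3.1.** *Let $\alpha\in\pi_k$ with $k\ge3$. If $\xi_\alpha$ is cyclically constant, then $\Phi_m(\alpha)=0$ for all large $m$.*

*Proof.* By Lemma 2.2, $d\,w_m(\alpha)=\pm(t_m(\alpha)-\operatorname{inf}t_{m/2}(\alpha))=0$ in $\pi^{-k-1}(BC_m)$.

Let $\mathbb T$ be the circle group. The action of $\mathbb T/C_m$ on $BC_m=E\mathbb T/C_m$ is $\mu$, up to orientation, and the norm is $\mathbb T/C_m$-equivariant. The norm is injective, so $z=z_m(\alpha)$ satisfies $\mu_*(\ell\times z)=0$.

Let $\bar z$ be the image of $z$ in $\pi_k^s(B\mathbb T_+)$. Represent $z$ by a framed manifold over $BC_m$. The pullback to it of the circle bundle $BC_m\to B\mathbb T$ is trivial. Hence $\mu_*(\ell\times z)$ is the transfer of $\bar z$ along this bundle.

The bundle is $S(\lambda^m)$, where $\lambda$ is the tautological line bundle. Its transfer lies in the cofibre sequence
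$$B\mathbb T^{-\lambda^m}\to\Sigma^\infty_+B\mathbb T\to\Sigma^{-1}\Sigma^\infty_+BC_m .$$
So $\bar z$ lifts to $B\mathbb T^{-\lambda^m}$. The first map of the sequence factors as
$$B\mathbb T^{-\lambda^{m}}\to B\mathbb T^{-\lambda^{m/2}}\to\dots\to B\mathbb T^{-\lambda}\to\Sigma^\infty_+B\mathbb T,$$
where the first $i$ arrows are dual to the fibrewise squaring maps. These have degree $2$ on fibres, so they vanish in mod $2$ cohomology. Thus $\Phi_m(\alpha)$, which is the image of $\bar z$ in $\pi_k$, has Adams filtration at least $i$. Since $\pi_k$ is finite, it vanishes for large $i$. ∎

### 3.3 The operation on the $K(1)$-local sphere

Since $u$ is an $E_\infty$ map and commutes with norms, we have $u\Phi_m=\Psi_mu$, where
$$\Psi_m(v)=\int_{C_m}\big(P_m(1+v)-\operatorname{inf}P_{m/2}(1+v)\big),\qquad v\in\widetilde R^0(Y).$$
In particular $\Phi_m$ preserves $\ker u$.

**Lemma 3.2.** *If $k=8j+1\ge9$ and $v\in\pi_kR$, then $\Psi_m(v)=\varepsilon v$.*

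*Proof.* As $2v=0$, the class $v$ extends over the Moore space $M=S^k\cup_2e^{k+1}$. In this range the Adams map $\Sigma^8M\to M$ exists as a map of spaces (see [Da]), and it is an isomorphism in $R$-cohomology. By naturality it suffices to prove the formula for all $v\in\widetilde R^0(Y)$, where $Y=\Sigma^sM$ and $s$ is large.

Expand
$$P_m(1+v)=\sum_I\operatorname{tr}_{H_I}^{C_m}(v^{\wedge I}),$$
where $I$ runs over the orbits of subsets of $C_m$, and $H_I$ is the stabiliser of $I$. We claim that the terms with $|I|\ge2$ vanish.

Put $H=H_I$ and $W=\mathbb R^I/\mathbb R\ne0$, and let $a:S^0\to S^W$ be the inclusion. The diagonal $Y\to Y^{\wedge I}$ factors equivariantly through $a^s\wedge Y$. So $v^{\wedge I}$ is divisible by $a^s$ in the representation-graded homotopy of $F(M,R)^{hH}$.

The spectrum $F(M,R)$ is a module over the ring spectrum $D=F(M,M\wedge R)$, and $D^{tH}=0$ by (H4). Therefore
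$$\operatorname*{colim}_s(S^{sW}\wedge D)^{hH}=\operatorname*{colim}_s(S^{sW}\wedge D)_{hH}=0,$$
the last equality because $a$ is non-equivariantly null. So $a$ is nilpotent on $D$, which proves the claim.

Thus $P_m(1+v)=1+v[C_m/1]$, and similarly $\operatorname{inf}P_{m/2}(1+v)=1+v[C_m/C_2]$. Hence $\Psi_m(v)=v(1-|BC_2|)=\varepsilon v$. ∎

### 3.4 The operation on the cokernel of $J$

**Proposition 3.3.** *For $j>0$, the map $\Phi_m$ is injective on $\ker u\subset\pi_j$.*

*Proof.* Let $G$ be an elementary abelian $2$-group, and put
$$\mathcal K=[BG,\mathcal C]=\ker u\subset I(G)\otimes\mathbb Z_2 .$$
We first show that $\Phi_m:\mathcal K\to\mathcal K$ is onto.

For $H\le G$, write $y(H)\in\mathbb Z_2$ for the mark of $y$ at $H$, that is, its number of $H$-fixed points. An element of $I(G)\otimes\mathbb Z_2$ is determined by its marks, and these are even. If $y\in\mathcal K$, its image in the $K$-theory of $BG$ vanishes, hence so does its permutation character. So $y(H)=0$ for cyclic $H$.

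*Step 1: the marks of $\Phi_m(y)$.* Let $y\in I(G)$ and $g=1+y$. Represent $g$ by a self-map of a representation sphere. Then $w_m(y)\in A(G\times C_m)$ is a virtual set with free $C_m$-action, and $\Phi_m(y)$ is its quotient by $C_m$.

For a $C_m$-free set $T$ we have
$$|(T/C_m)^H|=\frac1m\sum_{\chi:H\to C_m}|T^{\Gamma_\chi}|,$$
where $\Gamma_\chi$ is the graph of $\chi$. If $H$ has rank $r$, there are $2^r$ homomorphisms $\chi$, all with image in $C_2$. The mark of $g^{\wedge m}$ at $\Gamma_\chi$ is $g(H)^m$ for trivial $\chi$, and $g(\ker\chi)^{m/2}$ otherwise. The mark of $\operatorname{inf}g^{\wedge m/2}$ is always $g(H)^{m/2}$. Thus
$$\Phi_m(y)(H)=\frac1m\Big(g(H)^m-2^rg(H)^{m/2}+\sum_{[H:H']=2}g(H')^{m/2}\Big).\tag{2}$$
By continuity, (2) holds on all of $I(G)\otimes\mathbb Z_2$.

*Step 2: if $\delta\in\mathcal K$ has zero marks at all proper subgroups of $H$, then $4\mid\delta(H)$.* We may assume that $H$ has rank $r\ge2$. By Möbius inversion, the element
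$$\theta=\sum_{j=0}^r(-1)^j\,2^{(j-1)(j-2)/2}\sum_{[H:H']=2^j}[H/H']\in A(H)$$
has mark $2$ at $H$ and mark $0$ at all proper subgroups. The restriction of $\delta$ to $H$ is therefore $\tfrac12\delta(H)\,\theta$.

Put $b=|BC_2|=1+\varepsilon$. By (H4) and the $q$-binomial theorem,
$$\int_Hu\theta=\sum_{j}(-1)^j2^{(j-1)(j-2)/2}\binom rj_{2}\,b^{r-j}=(2b-1)(b-1)\prod_{l=1}^{r-2}(b-2^l)=\varepsilon .$$
Since $u\delta=0$, we get $\tfrac12\delta(H)\,\varepsilon=0$. So $4\mid\delta(H)$.

*Step 3: surjectivity.* List the subgroups $H_1,H_2,\dots$ of $G$ by non-decreasing order. Let $\mathcal K_s\subset\mathcal K$ consist of the elements with zero marks at $H_1,\dots,H_s$. Suppose that $y,y'\in\mathcal K$ and $y-y'\in\mathcal K_{s-1}$. By (2), $\Phi_my-\Phi_my'\in\mathcal K_{s-1}$. We claim that the marks of these two differences at $H=H_s$ have the same $2$-adic valuation $\nu$.

For cyclic $H$ both marks vanish. Otherwise $r\ge2$. The numbers $p=1+y(H)$ and $p'=1+y'(H)$ are odd, and are congruent mod $4$ by Step 2. So $\nu(p^{2^j}-p'^{2^j})=\nu(p-p')+j$ for all $j\ge0$. By (2), the second mark is
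$$\frac{p^m-p'^m}{m}-2^{r-1}\,\frac{p^{m/2}-p'^{m/2}}{m/2}.$$
Since $r\ge2$, this has valuation $\nu(p-p')$, as claimed.

Hence $\Phi_m$ induces a distance-preserving map
$$(y+\mathcal K_{s-1})/\mathcal K_s\longrightarrow(\Phi_my+\mathcal K_{s-1})/\mathcal K_s.$$
Both sides are isometric to the same compact subgroup of $\mathbb Z_2$, so this map is onto. Any equation $\Phi_my=y''$ in $\mathcal K$ can therefore be solved modulo $\mathcal K_1,\mathcal K_2,\dots$ in turn. The last of these subgroups is zero, so $\Phi_m$ is onto $\mathcal K$.

*Step 4.* Let $f:\mathcal C\to\mathcal C$ be the composite of the inclusion, $\Phi_m$, and the retraction. By Step 3, every map $BG\to\mathcal C$ factors through $f$ up to homotopy. By the detection statement in (H3), $f^*$ is injective on $H^*(\mathcal C;\mathbb F_2)$. These groups are finite in each degree, so $f^*$ is bijective and $f$ is an equivalence. Since $\pi_j\mathcal C=\ker u$, the proposition follows. ∎

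### 3.5 Conclusion

Let $\xi_\alpha$ be cyclically constant and take $m$ large. Then $\Phi_m(\alpha)=0$ by Lemma 3.1. Since $\eta\alpha$ is the composite of $\alpha$ with a map of spaces $S^{k+1}\to S^k$, also $\Phi_m(\eta\alpha)=0$.

We claim that $hu(\eta\alpha)=0$. By (H2) this is automatic unless $k=8j+1\ge9$. In that case Lemma 3.2 gives
$$0=u\Phi_m(\alpha)=\varepsilon\,u(\alpha)=\partial\big(\eta\,hu(\alpha)\big).$$
The map $\partial$ is injective on $\pi_{8j+2}KO=\mathbb Z/2$, where $\psi^3=1$. This proves the claim.

By (H2) we can now write $\eta\alpha=\beta+\beta'$, with $\beta\in\operatorname{im}J$ and $u\beta'=0$. Lemmas 2.1 and 3.1 give $\Phi_m(\beta)=0$ for large $m$. As $\Phi_m$ is additive on homotopy groups, $\Phi_m(\beta')=0$. Proposition 3.3 gives $\beta'=0$. ∎

## 4. Cotangent bundles: proof of Corollary B(2)

Let $L\subset T^*\Sigma$ be closed and exact. Then $L\to\Sigma$ is a homotopy equivalence [Ab2, Kr]. By [ACGK, Theorem E], $L$ has a generating function of tube type. In the formulation of [AG, §2], this consists of the following.

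* A smooth bundle $W\subset\Sigma\times\mathbb R^M$. Each fibre is, up to compactly supported isotopy, the half-space $\{v_M\le0\}$ with one trivial handle attached.
* A function $F:W\to\mathbb R$, equal to $v_M$ outside a compact set. Its fibrewise gradient $\nabla F$ points outwards along $\partial W$, and vanishes transversely, exactly along a copy of $L$.

Intersect $W$ with a large cube in $\mathbb R^M$ and collapse the bottom face in each fibre. This gives a spherical fibration $\xi$ with compact fibres. For small $\epsilon>0$, the formula $\varphi(v)=v-\epsilon\nabla F(v)$ defines a self-map of $\xi$. It is homotopic to the identity, collapses a neighbourhood of the base section, and strictly decreases $F$ away from $L$.

Work over $\Sigma\times S^{2q+1}/C_m$. The trace $\tau_m(\xi)$ equals the fibrewise fixed point index of $\gamma\varphi^{\wedge m}$ away from the base section [DP]. This index is the Pontryagin–Thom class of the zero set of
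$$\mathbf v\longmapsto\mathbf v-\gamma\varphi^{\times m}(\mathbf v).$$
Every periodic point of $\varphi$ is a critical point of $F$. So the zero set is the diagonal copy of $L\times S^{2q+1}/C_m$.

Along it, the derivative respects the splitting $\mathbb R^M\otimes\rho=\mathbb R^M\oplus(\mathbb R^M\otimes\bar\rho)$. The component in $\mathbb R^M$ is $\epsilon\,d(\nabla F)$, exactly as for $m=1$. The other component is $1-D\varphi\otimes\gamma$. For small $\epsilon$ this is close to $1-\gamma$, and the isomorphisms $1-t\gamma$ of $\bar\rho$ join $1-\gamma$ to the identity.

So $\tau_m(\xi)=\tau_1(\xi)$ for every $q$. The groups $\pi^{-1}(\Sigma\times S^{2q+1}/C_m)$ are finite, so there is no $\lim^1$ term, and $\xi$ is cyclically constant.

Identify $\Sigma$ with $S^n$ up to homotopy. Then $\xi$ is a suspension of some $\xi_\alpha$. The case $m=1$ shows that $L$, oriented by its projection, has a framing with
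$$[L]=\langle\tau_1(\xi_\alpha),[\Sigma]\rangle=[\Sigma]+\eta\alpha .$$
By Theorem C and [KM], $L$ and $\Sigma$ differ by an element of $bP_{n+1}$. Finally, a symplectomorphism $T^*\Sigma'\to T^*\Sigma$ embeds $\Sigma'$ as a Lagrangian, which is exact because $H^1(\Sigma')=0$. ∎

## 5. Proof of Theorem A

### 5.1 Moduli spaces

Fix regular Floer data for each pair of branes. Chords are graded cohomologically. Let $\mathcal M_{xy}$ be the compactified space of strips from $x$ to $y$, of dimension $|y|-|x|-1$.

A *family* is a family of discs over a compact manifold with corners $B$, with boundary punctures, brane labels, strip-like ends and perturbation data. There is at most one output. The discs may break over faces of $B$, and near such faces the family is obtained by gluing. Write $\mathcal W(\mathbf x;y)$ for the compactified space of solutions with inputs $\mathbf x$ and output $y$. We use the following results of [FOOO, La], reviewed in [PS1, §8].

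**(F1)** For generic data, which may be prescribed on faces where they are already regular, $\mathcal M_{xy}$ and $\mathcal W(\mathbf x;y)$ are compact smooth manifolds with faces. The faces are the usual products, coming from strip breaking and from the faces of $B$. The atlas consists of all gluing charts defined by local hypersurface constraints and neck lengths, with gluing profile $1/r$.

**(F2)** There are virtual vector spaces $V_x$ of dimension $|x|$, and stable isomorphisms
$$V_x\oplus T\mathcal M_{xy}\oplus\mathbb R\cong V_y,\qquad \bigoplus_jV_{x_j}\oplus T\mathcal W(\mathbf x;y)\cong V_y\oplus TB,$$
compatible with faces. If there is no output, $V_y$ is replaced by $\mathbb R^n$.

We need to recall how (F2) is obtained. The space $V_x$ is the index of a fixed *cap*. A cap is a Cauchy–Riemann problem on a disc with output $x$, together with a nullhomotopy of its boundary condition extending those of the branes. One glues the fixed caps to the inputs of the linearised operator, and uses that the space of caps for $y$ is stably contractible. With no output, one deforms instead to the standard $\bar\partial$-problem on the closed disc, whose index is the space $\mathbb R^n$ of constants.

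*Free symmetries.* Suppose that $C_m$ acts on a family, permuting the inputs and acting **freely** on $B$. Then (F1) and (F2) hold equivariantly, for the following reasons.

* Regularity is achieved by perturbations supported over small open sets of $B/C_m$.
* The atlas in (F1) is preserved by isomorphisms of families.
* The remaining choices are collars, splittings, stabilisations and deformations to fixed caps. They are made by induction over strata, from spaces which are contractible, or as highly connected as desired after stabilising. Over proper faces they are products of earlier choices, hence already invariant. The action on $\bigsqcup\mathcal W(\mathbf x;y)$ is free, so we may extend them over the quotient.

*Constant discs.* For the unperturbed closed disc with boundary on a brane $O$, the moduli space is $O$, by exactness. The nullhomotopy of the Gauss map deforms the linearised problem to the standard one through problems with constant boundary conditions. All their solutions are constant, hence fixed by rotations. Therefore:

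**(F3)** On constant discs, (F2) gives the brane framing of $O$, with trivial $C_m$-action.

A *flow module of shift $D$* consists of compact manifolds $\mathcal A_y$ with faces $\mathcal A_x\times\mathcal M_{xy}$, and compatible stable isomorphisms $T\mathcal A_y\cong V_y\oplus\mathbb R^D$ [PS1, §4]. Given modules $\mathcal A^1,\dots,\mathcal A^r$ at the inputs of a family, their *contraction* is
$$\bigcup_{\mathbf x}\mathcal A^1_{x_1}\times\dots\times\mathcal A^r_{x_r}\times\mathcal W(\mathbf x;y).$$
The pieces are glued along the faces with a strip at an input, each of which occurs twice.

We smooth and frame the contraction as in [PS1, §4], treating all inputs at once so as to preserve symmetry. Thicken each piece by $[0,\epsilon)^r$ and glue using collars. Let $s_{j,x}$ be the collar coordinate of the face indexed by the chord $x$ at input $j$, cut off to a positive constant away from that face. For small $\delta>0$, take the level set
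$$\prod_xs_{j,x}=\delta\qquad(j=1,\dots,r).$$
The same formula rounds the corners between the faces lying over a face of $B$ where a neck breaks. The resulting face is the iterated contraction. All of this commutes with permutations of the inputs.

### 5.2 Twisting by a spherical fibration

Let $c:L\to S^n$ be a degree one map collapsing the complement of a small ball, which contains no endpoint of a chord, to the base point. Fix $\alpha\in\pi_{n-1}$. Model $\xi_\alpha$ and its inverse by sectioned fibrations $\xi,\xi'$ over $S^n$ with fibres equivalent to $S^N$, where $N$ is large and even. Choose fibrewise duality maps
$$\mathrm{coev}:S^{2N}\to\xi'\wedge\xi,\qquad\mathrm{ev}:\xi\wedge\xi'\to S^{2N}.$$
Choose also a path-lifting function for $\xi$ which preserves the section and is the identity on paths of length zero.

For $p\in L$, let $E_p$ be the space of pairs consisting of a point of $\xi$ and a Moore path in $S^n$ from its projection to $c(p)$. Pairs whose point lies on the section are collapsed to a base point. Define $E'_p$ likewise, using $\xi'$ and paths starting at $c(p)$. Both spaces are equivalent to $S^N$.

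A path in $L$ from $p$ to $p'$ gives maps $E_p\to E_{p'}$ and $E'_{p'}\to E'_p$ by concatenation. It also gives a pairing $E_p\wedge E'_{p'}\to S^{2N}$: lift along the concatenation of all three paths, then apply $\mathrm{ev}$. These operations are strictly compatible with concatenation. Put $N_L=N$. On $K$ put $E_p=E'_p=S^0$ and $N_K=0$.

For $O,O'\in\{K,L\}$ and a chord $x$ from $O$ to $O'$, let $\Lambda_x=E'_{x(0)}\wedge E_{x(1)}$. Parametrise the boundary arcs of Floer solutions by arc length. By exponential decay, this is continuous on compactified moduli spaces and compatible with breaking. So a strip from $x$ to $y$ gives a map $\Lambda_x\to\Lambda_y$.

A *labelled module of degree $t$* is a flow module of shift $t+N_O+N_{O'}+j$, with $j$ even, together with maps $\mathcal A_x\to\Lambda_x\wedge S^j$ compatible with the action of strips. Let $\mathcal F_t(O,O')$ be the group of these, modulo three relations:

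* bordism;
* modules labelled entirely by base points are zero;
* $\mathcal A\sim\mathcal A\times S^2$, which raises $j$ by two.

Contractions inherit labels, by applying the pairing along each boundary arc between two inputs. Triangles therefore give a product, which we write from left to right. The one-parameter family of discs with three inputs shows that it is associative.

Define $e_O\in\mathcal F_0(O,O)$ using discs with one output and one boundary marked point. Multiply their moduli spaces by $S^{2N_O}$, and label them by $\mathrm{coev}$ at the marked point together with the two boundary arcs. Gluing two such discs to a triangle gives a disc with two marked points. Sliding these points together and applying the triangle identity for $\mathrm{ev}$ and $\mathrm{coev}$ gives $e_Oe_O=e_O$.

*The spectral sequence.* Let $\mathcal F^{[p,p']}$ be defined using only chords with degrees in $[p,p']$. There is a long exact sequence
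$$\cdots\to\mathcal F_t^{[p',p']}\to\mathcal F_t^{[p,p']}\to\mathcal F_t^{[p,p'-1]}\to\mathcal F_{t-1}^{[p',p']}\to\cdots.$$
The connecting map sends $\mathcal A$ to the closed labelled manifolds $Z_z=\bigcup_x\mathcal A_x\times\mathcal M_{xz}$, for $|z|=p'$. Exactness is the obstruction theory of [PS1, §5], with labels carried along:

* An extension of $\mathcal A$ over $z$ is a nullbordism of $Z_z$.
* If $\mathcal R$ is a nullbordism of $\mathcal A$ below degree $p'$, then $\mathcal A$ is bordant to the collection of closed manifolds $\mathcal A_z\cup\bigcup_x\mathcal R_x\times\mathcal M_{xz}$.
* A nullbordism of a module concentrated in degree $p'$ restricts, in lower degrees, to a preimage of that module under the connecting map.

The modules labelled by base points form a natural direct summand, so discarding them preserves exactness, as does the colimit over $j$. Since $\Lambda_x\simeq S^{N_O+N_{O'}}$, we get a spectral sequence with finitely many columns,
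$$E_2^{p,q}=HF^p(O,O';\pi_q)\Longrightarrow\mathcal F_{q-p}(O,O'),\qquad d_r:E_r^{p,q}\to E_r^{p+r,q+r-1}.$$
The same holds for unlabelled modules.

As $\pi_q=0$ for $q<0$, each $a\in\mathcal F_0$ has a representative which is empty in negative degrees. It has a leading term $\bar a\in HF^0$. Triangles with inputs $x,x'$ and output $y$ exist only if $|y|\ge|x|+|x'|$. So multiplication by $a$ is a map of spectral sequences, and on $E_2$ it is the Floer product with $\bar a$.

Hence multiplication by $a$ is bijective whenever $\bar a$ is an isomorphism. In particular the idempotents $e_O$ are units. By the Yoneda lemma, $a$ is invertible whenever $\bar a$ is.

The next statement is a special case of the lifting theorem of [PS3]. We prove it in the present model.

**Proposition 5.1.** *For some $\alpha\in\pi_{n-1}$ there are $a\in\mathcal F_0(K,L)$ and $b\in\mathcal F_0(L,K)$ with $ab=e_K$ and $ba=e_L$.*

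*Proof.* Let $\bar a\in HF^0(K,L)$ be an isomorphism. It suffices to lift it. We have $HF^*(K,L)\cong H^*(L)$, so the only obstruction is $d_n\bar a\in HF^n(K,L;\pi_{n-1})\cong\pi_{n-1}$. For the same reason, $\bar a$ lifts to an unlabelled module $\mathcal A$ on the chords of degrees $0,\dots,n-1$.

Choose a generic point $o$ in the ball defining $c$. The boundaries of strips in moduli spaces of dimension at most $n-2$ miss $o$. Since $\Omega(S^n\smallsetminus c(o))$ is contractible, we can inductively choose maps from the $\mathcal A_x$ to it which are compatible with appending boundaries of strips. Pairing these loops with points of the fibre of $\xi$ over the base point labels $\mathcal A\times S^N$, for every $\alpha$.

For $|z|=n$, the manifold $Z_z$ now maps to $\Omega S^n$. It defines a class
$$(\theta_z,\kappa_z)\in\Omega^{fr}_{n-1}(\Omega S^n)=\pi_{n-1}\oplus\mathbb Z,$$
which is independent of $\alpha$. The monodromy of $\xi$ on $S^{n-1}\subset\Omega S^n$ is $1+\alpha$. So $d_n\bar a$ is represented by $\sum_z(\theta_z+\kappa_z\alpha)z$.

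The integer $\kappa_z$ counts passages of the loops through $c(o)$. These come only from $\mathcal A_x\times\mathcal M_{xz}$ with $|x|=0$. Thus $\sum\kappa_zz$ is the usual action of the point class in $H^n(L)$ on $\bar a$. It generates $HF^n(K,L)$, because $\bar a$ is an isomorphism. So we can choose $\alpha$ with $d_n\bar a=0$. ∎

### 5.3 Cyclic traces of endomorphisms

Let $S=S^{2q+1}$, with its standard free $C_m$-action.

**Proposition 5.2.** *There are functions $T_m:\mathcal F_0(O,O)\to\pi^{-n}(S/C_m)$ such that*
$$T_m(ab)=T_m(ba),\qquad T_m(e_K)=[K]\cdot1,\qquad T_m(e_L)=[L]\cdot1+t_m(\alpha),$$
*for all $a\in\mathcal F_0(K,L)$ and $b\in\mathcal F_0(L,K)$. Here $[K]$ and $[L]$ are taken in $\pi_n$.*

*Proof.* Take the disc with $m$ inputs at the roots of unity, no output, and boundary on $O$. Let $C_m$ act by rotation, and choose equivariant regular perturbation data parametrised by $B=S$.

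Let $\mathcal A$ be a labelled module of degree $0$, with shift $D=2N_O+j$. Contract $m$ copies of it. This gives a closed manifold $Z$ with a free $C_m$-action, an equivariant map to $B$, and an equivariant stable isomorphism
$$TZ\cong TB\oplus\mathbb R^n\oplus(\mathbb R^D\otimes\rho).$$
The labels give an equivariant map $Z\to S^{\mathbb R^D\otimes\rho}$: each arc contributes $S^{2N_O}$ and each input contributes $S^j$. As $N_O$ and $j$ are even, the different ways of matching these summands with those in $TZ$ differ by complex-linear equivariant maps. They are therefore homotopic.

The action is free, so we can make this map equivariantly transverse to $0$. Its zero set, divided by $C_m$, defines by Pontryagin–Thom a class $T_m(\mathcal A)\in\pi^{-n}(B/C_m)$.

The same construction applies over $S\times[0,1]$, and over $S\times[0,1]^m$ with $C_m$ permuting the coordinates. The faces of $Z$ then lie over the faces of $B$, and the class restricts to the classes defined by those faces. The two copies of $S/C_m$ at $(0,\dots,0)$ and $(1,\dots,1)$ are homotopic in $B/C_m$. So *they carry the same class*. We use this fact three times.

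*Well-definedness.* A family over $S\times[0,1]$ shows independence of the perturbation data. If $\mathcal R$ is a bordism from $\mathcal A$ to $\mathcal A'$, contracting $m$ copies of $\mathcal R$ gives a manifold over $S\times[0,1]^m$. Hence $T_m(\mathcal A)=T_m(\mathcal A')$. Components involving a module labelled by base points contribute no zeros. Stabilising by $S^2$ does not change the zero set.

*Cyclicity.* Glue a triangle to each input of the disc, with $m$ independent gluing parameters in $[0,1]$. This gives an equivariant family over $S\times[0,1]^m$. Insert $a$ and $b$ in each triangle.

At $(0,\dots,0)$ all necks are broken, and the class is $T_m(ab)$. At $(1,\dots,1)$ it is the class of a $C_m$-symmetric disc with $2m$ inputs, carrying $a$ and $b$ alternately. The same description holds for $T_m(ba)$. Such symmetric discs form a connected space, and their perturbation data can be interpolated. A family over $S\times[0,1]$ therefore gives $T_m(ab)=T_m(ba)$.

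*Units.* In the same way, glue the disc defining $e_O$ to each input. At $(1,\dots,1)$ we get a closed disc with $m$ symmetric boundary marked points. Deform its perturbation data equivariantly to zero Hamiltonian term and a fixed almost complex structure.

The solutions are now the constant discs. By (F3), $Z=S\times O\times(S^{2N_O})^m$ with the product framing. All boundary paths have length zero. So the label applies $\mathrm{coev}$ at each marked point, and then pairs the $\xi$-factor at each point with the $\xi'$-factor at the next. This is the definition of $\operatorname{tr}(\gamma\mid c^*\xi^{\wedge m})$. Since $c$ has degree one,
$$T_m(e_L)=\langle c^*\tau_m(\xi_\alpha),[L]\rangle=[L]\cdot1+t_m(\alpha).$$
On $K$ the labels are trivial, so $T_m(e_K)=[K]\cdot1$. ∎

### 5.4 End of the proof

Choose $\alpha,a,b$ as in Proposition 5.1. Proposition 5.2 gives
$$t_m(\alpha)=([K]-[L])\cdot1\quad\text{in }\pi^{-n}(S^{2q+1}/C_m)$$
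for all $m$ and $q$. The groups $\pi^{-n-1}(S^{2q+1}/C_m)$ are finite, so the identity holds in $\pi^{-n}(BC_m)$. Thus $\xi_\alpha$ is cyclically constant. By Theorem C, $\beta=\eta\alpha$ lies in $\operatorname{im}J$.

Now repeat the proof of Proposition 5.2 with $m=1$ and $S$ a point, recording the evaluation at the centre of the disc. All the bordisms then map to $X$, and we obtain
$$[K]=[L]\cap c^*(1+\eta\alpha)=[L]+\beta\cdot[\mathrm{pt}]\quad\text{in }\Omega_n^{fr}(X).$$

If $n\equiv2,4,5,6\pmod 8$, then $\operatorname{im}J=0$. If $n\equiv7\pmod8$, then $u\alpha\in\pi_{n-1}R=0$, so $u\beta=0$, and $\beta=0$ by (H2). This proves Theorem A. ∎
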